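\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm,geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hU}{\widehat{U}}
\newcommand{\tU}{\widetilde{U}}
\newcommand{\Asl}{\mathrm{Asl}}
\newcommand{\capa}{\mathrm{cap}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title[Aging for Langevin Dynamics in a Gaussian Landscape]{Aging and Fractional Kinetics for Langevin Dynamics in a Gaussian Landscape: Beyond Markov Chain Reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
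The metastable behavior of a diffusion at a small temperature $\epsilon$ is usually described by a Markov chain on its wells, on time scales $e^{h/\epsilon}$. A disordered potential on the whole space has wells of every depth, and its long-time behavior lies beyond all these scales. In this article, we determine that behavior for the Langevin dynamics in a smooth stationary Gaussian potential on $\R^d$, $d\ge3$.

On the time scale $e^{\alpha/\epsilon^2}$, the rescaled path converges to the fractional kinetics process of index $\alpha$ if $0<\alpha<1$, and to Brownian motion if $\alpha\ge1$. For $\alpha<1$, the particle sits in a well of depth about $\alpha/\epsilon$ and it ages: the probability of finding it at the same microscopic location at two times converges to the generalized arcsine law. Thus the predictions of the trap model are derived from the stochastic differential equation itself. The proof rests on a flatness estimate for the resolvent of a trace process, with a rate that is independent of the ellipticity contrast and a constant that is polynomial in it.
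\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Results}\label{sec1}

A particle in a potential at low temperature stays near local minima for long periods and moves between them rarely. For finitely many wells this picture has become a precise theory, with sharp transition times \cite{BEGK} and limiting Markov chains on all time scales \cite{LLS24,LLS25}. Kim and Lee \cite{KL26} recently extended the reduction to a Markov chain to countably many wells, with disordered and infinite systems among their motivations.

A disordered potential, however, contains wells of every depth. The longer the particle runs, the deeper are the wells it finds, and the slower it becomes. This phenomenon is called \emph{aging}. In this article, we prove that it occurs, and find when it ends, for the Langevin dynamics in a Gaussian potential.

\subsection{Review on dynamics with infinitely many wells}

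\subsubsection{Markov chain reduction}
In the approach of Beltr\'an and Landim \cite{BL10}, one shows that the trace of the process on the wells is close to a Markov chain. Landim, Marcondes and Seo \cite{LMS25} characterized this property by the flatness of resolvent solutions on each well. Kim and Lee \cite{KL26} proved the characterization for countably many wells, by adding compactness conditions. Their Langevin example is one-dimensional, and its smallest barrier is separated by a gap from the higher ones. They treat the time scale of that barrier, and point to higher dimensions and later time scales as extensions. For small-noise limits in random media, see also Mathieu \cite{Mat94}. In the Markov chain description, the number of wells visited in the chosen time window stays bounded in probability.

\subsubsection{Trap models}
For longer times, physicists replace the dynamics by a trap model \cite{Bou92}, which is a random walk with random holding times. Gaussian energies are the standard choice for rough potentials and disordered conductors \cite{Zwa88,Bas93}. For Gaussian traps, Monthus and Bouchaud \cite{MB96} predicted a long but finite period of aging, with an exponent that drifts with the time scale. The corresponding stable limits for sums of independent random exponentials are in \cite{BBM05}.

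For lattice trap models whose holding times have a fixed heavy tail, convergence to fractional kinetics was proved by Ben Arous and \v Cern\'y \cite{BAC07}, Barlow and \v Cern\'y \cite{BC11}, and Mourrat \cite{Mou11}. These are the closest earlier results. Aging has also been proved for Metropolis dynamics of the random energy model, which is a mean-field landscape with independent energies \cite{CW17,Gay19}. We know of no earlier proof of fractional kinetics or of arcsine aging for a Langevin dynamics in a Gaussian potential in fixed dimension $d\ge3$.

\subsubsection{Homogenization}
At a fixed temperature, the dynamics in a Gaussian potential is eventually diffusive \cite{CD16}; see \cite{CGQ} for quantitative homogenization of log-normal coefficients. So aging can only be seen in a joint limit of long times and low temperatures. In this limit the conductivity $e^{-U/\epsilon}$ has contrast at least $e^{c/\epsilon}$, even after its extreme values are discarded. The high-contrast theory of Armstrong and Kuusi \cite{AK} gives homogenization beyond the length $\exp(C\log^2(\text{contrast}))$. Here that length is at least $e^{C/\epsilon^2}$, whereas aging takes place at the lengths $e^{c/\epsilon^2}$ with $0<c<1/4$.

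\subsection{Novelty of the article}

\subsubsection{Main result: a non-Markovian reduced model}
The scales can be guessed as follows. Wells of depth $y/\epsilon$ have density about $e^{-y^2/2\epsilon^2}$, and they hold the particle for a time about $e^{y/\epsilon^2}$. In dimension $d\ge3$, a diffusive path of diameter $n$ meets about $n^2$ wells. At time $e^{\alpha/\epsilon^2}$ the relevant wells should therefore have $y=\alpha$, and the displacement should satisfy $n^2\approx e^{\alpha^2/2\epsilon^2}$. Near this depth, the holding times have a power tail of index $\alpha$. When $\alpha$ exceeds $1$, they begin to obey the law of large numbers.

Theorems \ref{t:FK} and \ref{t:aging} confirm this picture. No trap structure is assumed, and the particle moves among the wells through a correlated landscape with arbitrarily high barriers.

\subsubsection{Method: flatness of the resolvent across the wells}
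As in \cite{LMS25,KL26}, we obtain the limit from a resolvent equation. We use the resolvent of the trace process on the region where the potential is moderate, with a second parameter that records the real time. We show that its solution is flat, not on each well, but across the whole landscape (Proposition \ref{p:R}).

The proof uses a variance inequality in the environment, as in Naddaf and Spencer \cite{NS98} and Gloria and Otto \cite{GO11}. Apart from that, it only needs the Poincar\'e, Sobolev and Nash inequalities. This is why the contrast enters polynomially. The stable index is then found by a Cameron--Martin shift that deepens a single well.

The study of the clock through the environment seen from the particle is close in spirit to \cite{Mou11}. The capacity formula of Lemma \ref{l:well} is of the type found by Cioranescu and Murat \cite{CM82}.

\subsection{Model and main results}

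Let $\xi$ be a white noise on $\R^d$, with law $\mathbb P$ and expectation $\E$.

\begin{assumption}\label{assu}
The dimension is $d\ge3$. The kernel $\varrho:\R^d\to[0,\infty)$ is smooth, radial, and non-increasing in $|x|$, with $\int\varrho^2=1$. The kernel and each of its derivatives decay exponentially.
\end{assumption}

The potential is $U:=\varrho*\xi$. It is a smooth stationary centered Gaussian field with covariance $\Gamma:=\varrho*\varrho$. The function $\Gamma$ is radial and non-increasing, it tends to $0$ at infinity, and $\Gamma(x)<\Gamma(0)=1$ for $x\neq0$. An example is $\Gamma(x)=e^{-|x|^2/2}$. Given $U$, let $\mathbb Q^{U}_\epsilon$ be the law of the solution to
\begin{equation}\label{eq:SDE}
{\rm d}\bm x_\epsilon(t)=-\nabla U(\bm x_\epsilon(t))\,{\rm d}t+\sqrt{2\epsilon}\,{\rm d}\mathbf W_t,\qquad \bm x_\epsilon(0)=0,
\end{equation}
where $\mathbf W$ is a standard Brownian motion. Almost surely $\nabla U$ grows sublinearly, so there is no explosion.

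Fix any time scale $\theta_\epsilon$ with
\[
\lim_{\epsilon\to0}\epsilon^2\log\theta_\epsilon=\alpha\in(0,\infty),
\]
and set
\begin{equation}\label{eq:phi}
\kappa:=\alpha\wedge1,\qquad
\varphi:=\min_{y\in\R}\Big\{\frac{y^2}2+(\alpha-y)_+\Big\}=
\begin{cases}\alpha^2/2&\text{if }\alpha\le1,\\ \alpha-1/2&\text{if }\alpha\ge1.\end{cases}
\end{equation}
The minimum is attained only at $y=\kappa$.

Let $\mathbf B$ be a standard Brownian motion in $\R^d$. Let $S_\kappa$ be an independent subordinator such that $S_\kappa(s)$ has Laplace transform $e^{-s\lambda^\kappa}$. The \emph{fractional kinetics process} is
\[
Z_\kappa(t):=\mathbf B(S_\kappa^{-1}(t)),\qquad S_\kappa^{-1}(t):=\inf\{s:S_\kappa(s)>t\}.
\]
We have $Z_1=\mathbf B$, while $Z_\kappa$ is not Markovian for $\kappa<1$.

\begin{thm}\label{t:FK}
Under Assumption \ref{assu}, there are deterministic numbers $n_\epsilon$ with $\epsilon^2\log n_\epsilon\to\varphi/2$ such that the following holds. In $\mathbb P$-probability as $\epsilon\to0$, the law of
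\[
\big(n_\epsilon^{-1}\bm x_\epsilon(\theta_\epsilon t)\big)_{t\ge0}
\]
under $\mathbb Q^U_\epsilon$ converges weakly on $C([0,\infty);\R^d)$ to the law of $Z_\kappa$.
\end{thm}

The second theorem concerns the microscopic position. For $\alpha<1$ and $0\le p\le1$, let
\[
\Asl_\alpha(p):=\frac{\sin\pi\alpha}{\pi}\int_0^p y^{\alpha-1}(1-y)^{-\alpha}\,{\rm d}y .
\]

\begin{thm}\label{t:aging}
Suppose that Assumption \ref{assu} holds and that $\alpha<1$. For all $0<s<t$ and $\delta>0$, the following limits hold in $\mathbb P$-probability as $\epsilon\to0$.
\begin{enumerate}
\item (Depth) $\mathbb Q^U_\epsilon\big[\,|\epsilon U(\bm x_\epsilon(\theta_\epsilon t))+\alpha|>\delta\,\big]\to0$.
\item (Aging) $\mathbb Q^U_\epsilon\big[\,|\bm x_\epsilon(\theta_\epsilon t)-\bm x_\epsilon(\theta_\epsilon s)|\le\delta\,\big]\to\Asl_\alpha(s/t)$.
\end{enumerate}
\end{thm}

\begin{rem}
For $\alpha\ge1$, the probability in (2) tends to $0$ by Theorem \ref{t:FK}. So, on the logarithmic scale, aging ends at time $e^{1/\epsilon^2}$ and at distance $e^{1/4\epsilon^2}$, whatever $d\ge3$ and $\varrho$ are. Afterwards the diffusivity is $n_\epsilon^2/\theta_\epsilon=e^{-(1+o(1))/2\epsilon^2}$.
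\end{rem}

\begin{rem}
The scale $n_\epsilon$ is defined in \eqref{eq:n}, and we compute only its leading exponent. The case $\alpha=0$ is not treated. Neither are the dimensions $d\le2$, since the proof of Proposition \ref{p:R} uses transience.
\end{rem}

In Section \ref{sec2} we state four conditions, and in Section \ref{sec3} we deduce both theorems from them. The conditions are verified in Sections \ref{sec4} and \ref{sec5}.

\section{Trace Process and Resolvent Conditions}\label{sec2}

\begin{notation}
Put $\beta:=1/\epsilon$ and $T:=\epsilon\theta_\epsilon=e^{(\alpha+o(1))\beta^2}$. We always take $\beta$ large. Constants $c,C>0$ may depend on $d,\varrho,\alpha$ and on parameters that are held fixed. They never depend on $\beta$, on the environment, or on a point of $\R^d$. The symbol $\Theta$ stands for a quantity $\exp(C\beta^{3/2})$, which may change from line to line. It absorbs all powers of $\beta$, and $\Theta=e^{o(\beta^2)}$. We write $B(x,r)$ for a Euclidean ball.
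\end{notation}

\subsection{Truncation and the good set}

Fix a smooth radial cutoff $\chi_0$ with $\one_{B(0,1/4)}\le\chi_0\le\one_{B(0,1/2)}$. Let $\varrho_\beta$ be $\varrho\,\chi_0(\cdot/\beta^3)$, normalized in $L^2$, and let $U_\beta:=\varrho_\beta*\xi$. Its covariance $\Gamma_\beta$ takes values in $[0,1]$, vanishes outside $B(0,\beta^3)$, and converges uniformly to $\Gamma$.

Let $R:=2\lceil\beta^{3d+5}\rceil$. A \emph{box} is a set $j+[0,1]^d$ with $j\in\Z^d$. A \emph{cell} is a set $Q_z:=Rz+[-R/2,R/2]^d$ with $z\in\Z^d$. Put $U^z:=\varrho_\beta*(\xi\one_{Q_z})$. The cell $Q_z$ is \emph{regular} if $\|U^z\|_{C^2}\le\beta^2$ and there are at most $\beta^{3d+4}$ boxes on which $\sup|U^z|>\sqrt\beta$. Define
\[
\hU:=\sum_{z:\,Q_z\text{ regular}}U^z,\qquad a:=e^{-\beta\hU},\qquad q:=a/T .
\]
At most $2^d$ of the fields $U^z$ are nonzero on any box. Hence
\begin{equation}\label{eq:loga}
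|\log a|+|\nabla\log a|\le C\beta^3 .
\end{equation}
Let $X$ be the diffusion with generator
\[
\mathcal L:=a^{-1}\nabla\cdot a\nabla=\Delta-\beta\nabla\hU\cdot\nabla .
\]
We write $P_x$ and $E_x$ for its law and expectation in a fixed environment, and $\mathcal E(f):=\int a|\nabla f|^2$. The next two lemmas are proved in Appendix \ref{appA}.

\begin{lem}\label{l:trunc}
A given cell is irregular with probability at most $e^{-c\beta^4}$. Moreover, fix $K>0$. With $\mathbb P$-probability tending to $1$, we have $|U-\hU|\le1$ on $B(0,e^{\beta^{5/2}})$, and the following hold uniformly in $x\in Q_0$.
\begin{enumerate}
\item With $P_x$-probability $1-o(1)$, the process $X$ stays in this ball up to time $KT$.
\item The law of $(X_t)_{t\le KT}$ under $P_x$ is within $o(1)$, in total variation, of the law of $(\bm x_\epsilon(\beta t))_{t\le KT}$ started from $x$.
\end{enumerate}
\end{lem}

\begin{lem}\label{l:good}
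There is a random union of boxes $\G$, with indicator $m:=\one_\G$, that has the following properties in every environment.
\begin{enumerate}
\item We have $\Theta^{-1}\le a\le\Theta$ on $\G$, and $|Q_z\setminus\G|\le CR^d/\beta$. The value $m(x)$ depends only on $\hU$ within $\ell^\infty$-distance $R/10$ of $x$. The construction commutes with translations by $R\Z^d$ and with the symmetries of the cube.
\item For every $z$ there is an integer $\ell\in[2R,3R]$ such that the \emph{shell} $\mathcal S=\{\ell\le|x-Rz|_\infty\le\ell+1\}$ lies in $\G$.
\item There is a Lipschitz map $\Phi:\R^d\to\R^d$ with $|\Phi(x)-x|\le R$ and $a|\nabla\Phi|^2\le\Theta m$.
\item For $f\in H^1_{\rm loc}$,
\begin{equation}\label{eq:poinc}
\inf_{b}\int_{|x|_\infty\le5R}m|f-b|^2\le\Theta\int_{|x|_\infty\le6R}a|\nabla f|^2 .
\end{equation}
For $f\in H^1\cap L^1$, $x\in\R^d$ and $\ell\ge1$,
\begin{align}
\int_{B(x,\ell)}m|f|^2&\le\Theta\,\ell^2\,\mathcal E(f),\label{eq:sob}\\
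\int m|f|^2&\le\Theta\,\mathcal E(f)+\Theta\,\mathcal E(f)^{\frac d{d+2}}\Big(\int m|f|\Big)^{\frac4{d+2}}.\label{eq:nash}
\end{align}
\end{enumerate}
\end{lem}

We use three standard local estimates. After a rescaling of space by $\beta^3$, the drift of $\mathcal L$ is bounded, by \eqref{eq:loga}. Therefore the local maximum principle and the interior $W^{2,p}$ estimate \cite[Theorems 9.20 and 9.11]{GT} give, with $B=B(x,\beta^{-3})$,
\begin{align}
f(x)&\le\Theta\int_Bf\qquad\text{if $f\ge0$ and $\mathcal Lf\ge0$ in $B$},\label{eq:E1}\\
|\nabla f(x)|&\le\Theta\big(\|\nabla f\|_{L^2(B)}+\|\mathcal Lf\|_{L^\infty(B)}\big).\label{eq:E2}
\end{align}
Aronson's bound \cite{Aro68} at time $\beta^{-6}$ shows that the transition density satisfies $p_t\le\Theta$ for all $t\ge1$. By reversibility,
\begin{equation}\label{eq:E3}
p_t(x,x')=p_t(x',x)\frac{a(x')}{a(x)}\le\Theta\,\frac{a(x')}{a(x)}\qquad\text{for }t\ge1 .
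\end{equation}

\subsection{The resolvent equation}

Throughout, $e^{-\beta^3}\le\nu\le1$. Given $X$, the \emph{$\nu$-clock} rings at the points $\zeta_1<\zeta_2<\cdots$ of a Poisson process with intensity $\nu\,m(X_t)\,a(X_t)^{-1}{\rm d}t$. We put $\zeta_0:=0$ and $\zeta:=\zeta_1$. The path between two consecutive rings is a \emph{step}.

Thus $(X_{\zeta_j})$ is the trace of $X$ on $\G$, timed so that Lebesgue measure on $\G$ is reversible, and sampled at rate $\nu$. The proof of Proposition \ref{p:K} shows that $\zeta<\infty$ almost surely. By the Feynman--Kac formula, for $\lambda\ge0$ and bounded $f$, the function $v(x)=E_x[e^{-\lambda\zeta/T}f(X_\zeta)]$ is a bounded weak solution of
\begin{equation}\label{eq:res}
(\nu m+\lambda q)\,v-\nabla\cdot a\nabla v=\nu mf .
\end{equation}

A random field is called \emph{stationary} if it is covariant under the translations of $\xi$ by $R\Z^d$. For such a field $F$, put
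\[
\langle F\rangle:=R^{-d}\,\E\int_{Q_0}F,\qquad\langle F\rangle_m:=\frac{\langle mF\rangle}{\langle m\rangle},\qquad\|F\|_m:=\langle|F|^2\rangle_m^{1/2}.
\]
Note that $\langle m\rangle\to1$. The divergence of a stationary vector field has mean zero, so we may integrate by parts inside $\langle\cdot\rangle$.

Let $\mathbf P$ be the annealed law under which $(\xi,X_0)$ has distribution proportional to $\mathbb P({\rm d}\xi)\,m(x)\one_{Q_0}(x)\,{\rm d}x$. Taking the mean of \eqref{eq:res} with $\lambda=0$ shows that, for bounded stationary $F$,
\begin{equation}\label{eq:stat}
\mathbf E\,[F(X_{\zeta_j})]=\langle F\rangle_m\qquad\text{for all }j\ge0 .
\end{equation}

Finally, put
\[
w_{\nu,\lambda}(x):=E_x[e^{-\lambda\zeta/T}],\qquad\Lambda_\nu(\lambda):=\nu\,\langle m(1-w_{\nu,\lambda})\rangle .
\]
Testing \eqref{eq:res} against $1$ and against $w=w_{\nu,\lambda}$ gives
\begin{equation}\label{eq:Lambda}
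\Lambda_\nu(\lambda)=\lambda\langle qw\rangle=\big\langle a|\nabla w|^2+\lambda qw^2+\nu m(1-w)^2\big\rangle .
\end{equation}
Moreover, $w$ minimizes the last expression among bounded stationary fields, because \eqref{eq:res} is its Euler--Lagrange equation.

\subsection{The four conditions}

Put $r_\nu:=\nu^{-1/2}\exp(\beta^{7/4})$.

\begin{prop}[Condition $\mathfrak K$, compactness]\label{p:K}
In every environment, for all $x\in\R^d$ and $r\ge r_\nu$,
\begin{equation}\label{eq:K}
P_x\Big[\sup_{t\le\zeta}|X_t-x|>r\Big]\le\exp(-\beta^5r/r_\nu).
\end{equation}
If $\nu\le\exp(-\beta^{7/4})$, then $\mathbf E|X_\zeta-X_0|^2\ge(\Theta\nu)^{-1}$.
\end{prop}

\begin{prop}[Condition $\mathfrak R$, resolvent]\label{p:R}
For $k\in\R^d$ and $\lambda\ge0$, let
\[
v(x):=E_x\big[e^{{\rm i}k\cdot X_\zeta-\lambda\zeta/T}\big],\qquad u(x):=e^{-{\rm i}k\cdot x}v(x).
\]
Then, uniformly in $\nu$, $k$ and $\lambda$,
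\[
\|u-\langle u\rangle_m\|_m^2\le\Theta\big(\nu^{-4/5}\langle a|\nabla v|^2\rangle+|k|^2\big)\le\Theta\big(\nu^{1/5}+|k|^2\big).
\]
\end{prop}

\begin{prop}[Condition $\mathfrak S$, scaling]\label{p:S}
Let $\nu=e^{-\gamma\beta^2}$ and $\nu'=e^{-\gamma'\beta^2}$ with fixed $\gamma,\gamma'\in(0,\varphi)$. Then, for every $\lambda>0$,
\[
\Lambda_\nu(1)=e^{-(\varphi+o(1))\beta^2}\qquad\text{and}\qquad\lim_{\beta\to\infty}\frac{\Lambda_{\nu'}(\lambda)}{\Lambda_\nu(1)}=\lambda^\kappa .
\]
\end{prop}

\begin{prop}[Condition $\mathfrak D$, deep wells]\label{p:D}
For every $\delta>0$ there are $\gamma\in(0,\varphi/2)$ and a stationary random set $\mathcal D$ such that the following hold with $\nu_0:=e^{-\gamma\beta^2}$.
\begin{enumerate}
\item For all $\nu$, we have $\langle q\,w_{\nu,1}\one_{\mathcal D^c}\rangle\le e^{-(\varphi+c)\beta^2}$.
\item For $x\in\mathcal D$ and $t\ge1$, we have $P_x[\delta<|X_t-x|\le2r_{\nu_0}]\le e^{-c\beta^2}$.
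\item For $x\in\mathcal D$ and $|x'-x|\le\delta$, we have $|\epsilon\hU(x')+\kappa|\le1-\Gamma(\delta e_1)+\delta$.
\end{enumerate}
\end{prop}

\section{Proofs of Theorems \ref{t:FK} and \ref{t:aging}}\label{sec3}

In this section we assume Propositions \ref{p:K}--\ref{p:D}.

We first reduce the problem. By Lemma \ref{l:trunc} and the stationarity of $U$, it suffices to prove both theorems for $X_{Tt}$ and $\hU$, when $X_0$ is uniform on $Q_0$ and independent of $\xi$. Realize this law of $(\xi,X_0)$ on one probability space for all $\beta$. By Lemma \ref{l:good}-(1), $\mathbf P$ is obtained from it by conditioning on an event of probability $1-o(1)$.

Hence, if $F_\beta\ge0$ and $\mathbf EF_\beta\to0$, then $E_{X_0}F_\beta\to0$ in probability. Convergence in probability can be tested along subsequences. We may therefore fix a realization of $(\xi,X_0)$ for which any given countable family of such limits holds. We do so without further comment.

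\subsection{Convergence of the path}

Fix $\nu:=\exp(-\frac{99}{100}\varphi\beta^2)$, and write $w_\lambda:=w_{\nu,\lambda}$ and $Y_j:=X_{\zeta_j}$. By Proposition \ref{p:S},
\begin{equation}\label{eq:J}
J:=\frac1{\langle1-w_1\rangle_m}=\frac{\nu\langle m\rangle}{\Lambda_\nu(1)}=e^{(\varphi/100+o(1))\beta^2},\qquad J\langle1-w_\lambda\rangle_m\to\lambda^\kappa .
\end{equation}
In particular $J\le\nu^{-1/90}$. Put
\[
b(x):=E_x[X_\zeta-x],\qquad A(x):=E_x\big[(X_\zeta-x)\otimes(X_\zeta-x)\big].
\]
By cubic symmetry, $\langle b\rangle_m=0$ and $\langle A\rangle_m=\varsigma^2I$ for some $\varsigma>0$. Proposition \ref{p:K} gives $\varsigma=\nu^{-1/2}e^{o(\beta^2)}$, and so $r_\nu=\varsigma e^{o(\beta^2)}$. Define
\begin{equation}\label{eq:n}
n=n_\epsilon:=\varsigma\sqrt J=e^{(\varphi/2+o(1))\beta^2}.
\end{equation}
Then $r_\nu/n\to0$ and $Jr_\nu^3/n^3\to0$.

\begin{lem}\label{l:char}
For all $K,\lambda>0$,
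\[
\lim_{\beta\to\infty}\mathbf E\sum_{j\le KJ}\Big(\frac{|b(Y_j)|}n+\frac{|A(Y_j)-\varsigma^2I|}{n^2}+|w_\lambda(Y_j)-\langle w_\lambda\rangle_m|\Big)=0 .
\]
\end{lem}

\begin{proof}
By \eqref{eq:stat} and Proposition \ref{p:R}, the last term contributes at most $J\Theta\nu^{1/10}$, which tends to $0$.

For the other terms, apply Proposition \ref{p:R} with $\lambda=0$ and $k=\nu^{1/30}e/r_\nu$, where $e$ is a unit vector. By \eqref{eq:K}, we have $E_x|X_\zeta-x|^3\le Cr_\nu^3$. Hence
\[
u=1+{\rm i}k\cdot b-\tfrac12k\cdot Ak+O(\nu^{1/10}).
\]
Since $\|u-\langle u\rangle_m\|_m\le\Theta\nu^{1/10}$, the imaginary and real parts give
\[
\|b\|_m\le\Theta\nu^{1/15}r_\nu,\qquad\|A-\varsigma^2I\|_m\le\Theta\nu^{1/30}r_\nu^2 .
\]
So the first two terms contribute at most $(\sqrt J\,\nu^{1/15}+\nu^{1/30})e^{o(\beta^2)}$, which tends to $0$.
\end{proof}

\begin{lem}\label{l:joint}
Put $\mathbf B^\beta(s):=(Y_{\lfloor Js\rfloor}-Y_0)/n$ and $S^\beta(s):=\zeta_{\lfloor Js\rfloor}/T$. Under $P_{X_0}$, the pair $(\mathbf B^\beta,S^\beta)$ converges in law to $(\mathbf B,S_\kappa)$ in the Skorokhod $J_1$ topology.
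\end{lem}

\begin{proof}
Let $\mathcal F_j$ be the history up to time $\zeta_j$. Write $D_j:=(Y_{j+1}-Y_j)/n$ and $\tau_j:=(\zeta_{j+1}-\zeta_j)/T$.

By Lemma \ref{l:char}, the sum of the absolute conditional means of the $D_j$, $j<Js$, tends to $0$. The sum of their conditional covariances tends to $sI$. The sum of their conditional third moments is $O(Jr_\nu^3/n^3)=o(1)$. The martingale invariance principle \cite[Theorem 7.1.4]{EK86} shows that $\mathbf B^\beta$ converges to $\mathbf B$.

Next, by \eqref{eq:K},
\[
E\big[\,|e^{{\rm i}k\cdot D_j}-1|\,(1-e^{-\lambda\tau_j})\,\big|\,\mathcal F_j\big]\le\frac{|k|r_\nu}n\big(1-w_\lambda(Y_j)\big)+2e^{-\beta^5}.
\]
Together with a Taylor expansion, \eqref{eq:J} and Lemma \ref{l:char}, this gives
\[
E\big[e^{{\rm i}k\cdot D_j-\lambda\tau_j}\,\big|\,\mathcal F_j\big]=1-\frac{|k|^2/2+\lambda^\kappa}J+\mathsf r_j,\qquad E\sum_{j\le KJ}|\mathsf r_j|\to0 .
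\]
Let $(k,\lambda)$ be piecewise constant in $j/J$. All factors have modulus at most $1$, so we may replace them one at a time, starting from the last, by the deterministic term above. The total error is at most $E\sum|\mathsf r_j|$. This proves the joint convergence of the finite-dimensional distributions.

Finally, let $j_0\le KJ$ be a stopping time, let $\eta>0$, and put $j_1:=j_0+\lceil\eta J\rceil$. Then
\[
E\big[1-e^{-(\zeta_{j_1}-\zeta_{j_0})/T}\big]\le E\sum_{j_0\le j<j_1}\big(1-w_1(Y_j)\big)\le\eta+o(1).
\]
So the increasing processes $S^\beta$ are tight by Aldous' criterion \cite[Theorem 16.10]{Bil99}. The pair is tight because $\mathbf B$ is continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:FK}]
Let $j(t)$ be the number of rings up to time $Tt$. The process $S_\kappa$ is strictly increasing and unbounded. So Lemma \ref{l:joint} implies that $(\mathbf B^\beta,j(\cdot)/J)$ converges in law to $(\mathbf B,S_\kappa^{-1})$, locally uniformly.

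By \eqref{eq:K}, with probability $1-o(1)$, none of the first $KJ$ steps moves farther than $r_\nu=o(n)$ from its starting point. Hence $(X_{Tt}-X_0)/n$ is locally uniformly close to $\mathbf B^\beta(j(t)/J)$. The latter converges to $Z_\kappa(t)$.
\end{proof}

\subsection{Aging}

Let $\alpha<1$. We recall the Dynkin--Lamperti law \cite[Chapter III]{Ber96}. The range of $S_\alpha$ misses $[s,t]$ with probability $\Asl_\alpha(s/t)$, and a fixed positive number almost surely lies inside a jump interval. Therefore Lemma \ref{l:joint} gives
\begin{equation}\label{eq:noring}
P_{X_0}\big[\text{the $\nu$-clock does not ring in }[Ts,Tt]\big]\to\Asl_\alpha(s/t).
\end{equation}
Fix $\delta>0$, and take $\nu_0>\nu$ and $\mathcal D$ from Proposition \ref{p:D}.

\begin{lem}\label{l:stay}
For $0<s<t$,
\[
\liminf_{\beta\to\infty}P_{X_0}\big[\text{the diameter of }X_{[Ts,Tt]}\text{ is at most }2r_{\nu_0}\big]\ge\Asl_\alpha(s/t).
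\]
\end{lem}

\begin{proof}
Construct the $\nu$-clock by keeping each ring of the $\nu_0$-clock independently with probability $\nu/\nu_0$. A $\nu$-step then consists of a geometric number of $\nu_0$-steps, with mean $\nu_0/\nu$. This number is independent of $X$ and of the $\nu_0$-clock. Let $T\tau^1,T\tau^2,\dots$ be the durations of these $\nu_0$-steps, and put
\[
\mathsf d:=\sum_i(1-e^{-\tau^i})-\big(1-e^{-\sum_i\tau^i}\big)\ge0 .
\]
By \eqref{eq:stat} and Proposition \ref{p:S}, every $\nu$-step satisfies
\[
\mathbf E\,\mathsf d=\frac{\Lambda_{\nu_0}(1)-\Lambda_\nu(1)}{\nu\langle m\rangle}=o(1/J).
\]

Suppose that a $\nu_0$-ring cuts the step into two parts, each of duration at least $\eta T$. Then $\mathsf d\ge(1-e^{-\eta})^2$. So, with probability $1-o(1)$, this happens in none of the first $KJ$ steps. Now apply \eqref{eq:noring} to $[s-\eta,t+\eta]$, let $K\to\infty$, and let $\eta\to0$. We find that the $\nu_0$-clock does not ring in $[Ts,Tt]$ with probability at least $\Asl_\alpha(s/t)-o(1)$.

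The expected number of $\nu_0$-steps involved is at most $e^{C\beta^2}$. By \eqref{eq:K}, with probability $1-o(1)$, each of them stays within $r_{\nu_0}$ of its starting point.
\end{proof}

\begin{lem}\label{l:occ}
For $t>0$, we have $\int_0^t\one\{X_{Ts}\notin\mathcal D\}\,{\rm d}s\to0$ in probability.
\end{lem}

\begin{proof}
The function
\[
g(x):=T^{-1}E_x\int_0^\zeta e^{-s/T}\,\one\{X_s\notin\mathcal D\}\,{\rm d}s
\]
solves $(\nu m+q)g-\nabla\cdot a\nabla g=q\one_{\mathcal D^c}$. Test this equation against $w_1$, and test the equation for $w_1$ against $g$. This gives $\nu\langle mg\rangle=\langle qw_1\one_{\mathcal D^c}\rangle$. By Proposition \ref{p:D}-(1), it follows that $\langle g\rangle_m=o(1/J)$.

Before time $Tt$, the discount factor within any step is at least $e^{-t}$. So the first $KJ$ steps contribute at most $e^t(KJ+1)\langle g\rangle_m=o(1)$ to the mean of the integral. Since $j(t)/J$ is tight, the lemma follows.
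\end{proof}

\begin{proof}[Proof of Theorem \ref{t:aging}]
By Theorem \ref{t:FK}, the upper limit of the probability in (2) is at most the probability that $Z_\alpha(s)=Z_\alpha(t)$. This equals $\Asl_\alpha(s/t)$.

For the lower bound, fix $0<s'<s$. Let $s''$ be uniform on $[s',(s'+s)/2]$ and independent of everything else, and put $x:=X_{Ts''}$. By Lemma \ref{l:occ}, we have $x\in\mathcal D$ with probability $1-o(1)$. By the Markov property and Proposition \ref{p:D}-(2), with probability $1-o(1)$, neither $X_{Ts}$ nor $X_{Tt}$ is at a distance in $(\delta,2r_{\nu_0}]$ from $x$. By Lemma \ref{l:stay}, both are within $2r_{\nu_0}$ of $x$ with probability at least $\Asl_\alpha(s'/t)-o(1)$.

So, with probability at least $\Asl_\alpha(s'/t)-o(1)$, both points are within $\delta$ of the same point of $\mathcal D$. Letting $s'\uparrow s$ proves (2), since $\delta$ is arbitrary. Letting $s',s\uparrow t$ and using Proposition \ref{p:D}-(3) with small $\delta$ proves (1).
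\end{proof}

\section{Compactness and Resolvent Conditions}\label{sec4}

\subsection{Compactness condition}

\begin{proof}[Proof of Proposition \ref{p:K}]
We use a weighted estimate of Agmon type. Let $p(x')$ be the $P_{x'}$-probability of leaving $B(x,r)$ before the first ring. Then $0\le p\le1$, and $\nabla\cdot a\nabla p=\nu mp$ in $B(x,r)$. For $\mu>0$, put
\[
\psi:=\exp\big(\mu\,(r-2R-|\Phi-x|)_+\big)-1 .
\]
This function vanishes near the boundary of the ball. Testing the equation against $\psi^2p$ and using Lemma \ref{l:good}-(3), we get
\[
\nu\int m\psi^2p^2\le\int a|\nabla\psi|^2p^2\le\Theta\mu^2\int_{B(x,r)}m(\psi+1)^2p^2 .
\]
Choose $\mu$ so that $\Theta\mu^2=\nu/4$. Then $\int m\psi^2p^2\le Cr^d$.

On a shell around the cell that contains $x$, we have $m=1$ and $\psi\ge e^{\mu r/2}$. Since $\mathcal Lp\ge0$, the estimate \eqref{eq:E1} bounds $p$ on the middle surface of the shell. The maximum principle extends the bound to the inside. Thus
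\[
p(x)\le\Theta\,r^{d/2}\exp(-r\sqrt\nu/\Theta).
\]
For $r\ge r_\nu$, this is at most $\exp(-\beta^5r/r_\nu)$, because $r_\nu\le e^{\beta^3}$. The process leaves every ball almost surely, so we also obtain $\zeta<\infty$.

For the lower bound, let $\ell$ be a multiple of $R$, and let $\mathcal Q_\ell$ be the union of the cells $Q_z$ with $|Rz|_\infty\le\ell$. Put
\[
g(x):=P_x[X_\zeta\in\mathcal Q_{2\ell}],\qquad I:=\int_{\mathcal Q_{2\ell}}mg .
\]
Testing \eqref{eq:res} against $g$ gives $\mathcal E(g)\le\nu I$. By the Cauchy--Schwarz inequality and \eqref{eq:sob}, we have $I^2\le\Theta\ell^{d+2}\nu I$. So we can choose a deterministic $\ell\ge(\Theta\nu)^{-1/2}$ for which $I\le\frac12|\G\cap\mathcal Q_\ell|$. Then
\[
\int_{\mathcal Q_\ell}m(x)\,P_x[\,|X_\zeta-x|\ge\ell\,]\,{\rm d}x\ge\tfrac12|\G\cap\mathcal Q_\ell| .
\]
Taking expectations gives $\mathbf P[|X_\zeta-X_0|\ge\ell]\ge1/2$.
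\end{proof}

\subsection{Resolvent condition}

Fix $\nu$, $k$ and $\lambda$, and let $v$ be as in Proposition \ref{p:R}. Let $F_z$ be the average of $v$ over $\G\cap Q_z$. Replace the noise in $Q_0$ by an independent copy, and mark the resulting objects with a prime. The key step is the following deterministic estimate. Its proof treats the modified region as a black box, so deep wells and high barriers in that region do no harm.

\begin{lem}\label{l:resample}
Let $N:=\int_{|x|_\infty\le6R}\big(a|\nabla v|^2+a'|\nabla v'|^2\big)$. Then
\[
\sum_{z\in\Z^d}|F_z-F_z'|^2\le\Theta\,\nu^{-4/(d+2)}N .
\]
\end{lem}

\begin{proof}
The coefficients of \eqref{eq:res} are real, so we may treat real and imaginary parts separately. We assume that $v$ and $v'$ are real.

Take a shell $\mathcal S\subset\G$ around $Q_0$, and let $D$ be the open cube that it encloses. Outside $D$ we have $a=a'$ and $m=m'$, by Lemma \ref{l:good}-(1). Hence $g:=v-v'$ satisfies
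\begin{equation}\label{eq:hom}
(\nu m+\lambda q)\,g=\nabla\cdot a\nabla g\qquad\text{outside }\overline D .
\end{equation}
The two diffusions can be coupled until they hit $\overline D$. So $g$ decays exponentially at infinity, by \eqref{eq:K}. Its gradient also decays exponentially in the local $L^2$ sense, by Caccioppoli's inequality. This justifies the integrations below.

Let $\chi$ be a $1$-Lipschitz function that equals $0$ on $D$ and $1$ outside $D\cup\mathcal S$, with $0\le\chi\le1$. Let $\bar g$ be the average of $g$ over $\mathcal S$, and put
\[
f:=\bar g+\chi\,(g-\bar g).
\]
On $\mathcal S$ we have $\Theta^{-1}\le a=a'\le\Theta$. So the Poincar\'e inequality on the shell gives
\begin{equation}\label{eq:shell}
\int_{\mathcal S}\big(|g-\bar g|^2+|\nabla g|^2+a|\nabla f|^2\big)\le\Theta N .
\end{equation}

\emph{Energy bound.} Testing \eqref{eq:hom} against $\chi g$ gives
\[
\int\chi\,a|\nabla g|^2\le\int_{\mathcal S}a|\nabla g|\,|g|\le\Theta\sqrt N\big(\sqrt N+|\bar g|\big).
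\]
Since $f$ is constant on $D$, it follows that $\mathcal E(f)\le\Theta(N+\sqrt N|\bar g|)$. On the other hand, $f=\bar g$ on $Q_0$, so \eqref{eq:sob} gives $\bar g^2\le\Theta\mathcal E(f)$. Together, these two bounds yield
\begin{equation}\label{eq:energy}
\bar g^2+\mathcal E(f)\le\Theta N .
\end{equation}

\emph{$L^1$ bound.} Test \eqref{eq:hom} against $\chi g/\sqrt{g^2+\eta}$ and let $\eta\downarrow0$. The term containing $|\nabla g|^2$ is nonnegative and can be dropped. We obtain
\[
\nu\int\chi\,m|g|\le\int_{\mathcal S}a|\nabla g|\le\Theta\sqrt N .
\]
With \eqref{eq:energy}, this gives $\int m|f|\le\Theta\sqrt N/\nu$.

\emph{Conclusion.} The Nash inequality \eqref{eq:nash} now gives
\[
\int mf^2\le\Theta\,\nu^{-4/(d+2)}N .
\]
If $Q_z$ does not meet $D\cup\mathcal S$, then $F_z-F_z'$ is the average of $f$ over $\G\cap Q_z$. So these cells satisfy the required bound.

There are boundedly many other cells. For each of them, \eqref{eq:poinc} shows that $F_z$ is within $\Theta\sqrt N$ of the average of $v$ over $\mathcal S$. The same holds for $F_z'$ and $v'$. The two shell averages differ by $\bar g$, which is bounded in \eqref{eq:energy}.
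\end{proof}

\begin{proof}[Proof of Proposition \ref{p:R}]
Let $F_0^{(z)}$ denote $F_0$ after the noise in $Q_z$ has been resampled. The Efron--Stein inequality states that
\[
\operatorname{Var}F_0\le\tfrac12\sum_z\E|F_0-F_0^{(z)}|^2 .
\]
The field $v$ is stationary up to a deterministic phase. So $|F_0-F_0^{(z)}|$ has the same law as $|F_{-z}-F'_{-z}|$. Lemma \ref{l:resample} and the assumption $d\ge3$ give
\[
\operatorname{Var}F_0\le\Theta\,\nu^{-4/5}\,\E N\le\Theta\,\nu^{-4/5}\langle a|\nabla v|^2\rangle .
\]
By \eqref{eq:poinc}, and since $|u-v|\le CR|k|$ on $Q_0$,
\[
\E\int_{Q_0}m|u-F_0|^2\le\Theta\big(\langle a|\nabla v|^2\rangle+|k|^2\big).
\]
The constant $\langle u\rangle_m$ is the closest constant to $u$ in the norm $\|\cdot\|_m$. This proves the first inequality.

For the second, test \eqref{eq:res} against the complex conjugate of $v$. Since $|v|\le1$, this gives $\langle a|\nabla v|^2\rangle\le\nu$.
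\end{proof}

\section{Scaling and Deep Well Conditions}\label{sec5}

In this section we prove Propositions \ref{p:S} and \ref{p:D}. The parameter $\lambda>0$ is fixed, and $w$ stands for $w_{\nu,\lambda}$.

\subsection{A priori bounds}

\begin{lem}\label{l:apriori}
In every environment, for all $\nu$ and $x$,
\[
\int_{B(x,R)}a|\nabla w|^2\le\Theta\qquad\text{and}\qquad q(x)w(x)\le\Theta\,(q(x)\wedge1).
\]
\end{lem}

\begin{proof}
Take a shell around the cell that contains $x$. Let $\chi$ be a $1$-Lipschitz cutoff that equals $1$ inside the shell and $0$ outside it. Then $\int a|\nabla\chi|^2\le\Theta$. Testing \eqref{eq:res} against $\chi^2w$ gives $\int\chi^2a|\nabla w|^2\le\Theta$. Testing it against $\chi^2$ then gives $\int\chi^2qw\le\Theta$.

If $q(x)\le1$, the second claim follows from $w\le1$. Suppose that $q(x)>1$. By \eqref{eq:loga}, we have $q\ge cq(x)$ on $B(x,\beta^{-3})$. In particular $m=0$ and $\mathcal Lw\ge0$ there. So \eqref{eq:E1} gives
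\[
q(x)w(x)\le\Theta\int_{B(x,\beta^{-3})}qw\le\Theta .\qedhere
\]
\end{proof}

For $x\in\R^d$, decompose the Gaussian field as
\[
U_\beta=-\beta y\,\Gamma_\beta(\cdot-x)+\tU,\qquad y:=-U_\beta(x)/\beta .
\]
Then $\beta y$ is a standard Gaussian variable, independent of $\tU$. If the cells near $x$ are regular, then
\[
q(x)\wedge1=\exp\big(-(\alpha-y)_+\beta^2+o(\beta^2)\big).
\]
Hence \eqref{eq:phi}, \eqref{eq:Lambda} and Lemmas \ref{l:trunc} and \ref{l:apriori} give, for all $\nu$,
\begin{equation}\label{eq:upper}
\Lambda_\nu(\lambda)\le e^{-(\varphi-o(1))\beta^2}.
\end{equation}

\begin{lem}\label{l:clock}
If $\nu=e^{-\gamma\beta^2}$ and $\nu'=e^{-\gamma'\beta^2}$ with $0<\gamma\le\gamma'<\varphi$, then $\Lambda_\nu(\lambda)/\Lambda_{\nu'}(\lambda)\to1$.
\end{lem}

\begin{proof}
By the variational description in \eqref{eq:Lambda}, the map $\mu\mapsto\Lambda_\mu=\Lambda_\mu(\lambda)$ is increasing and concave. Its derivative is $\langle m(1-w_{\mu,\lambda})^2\rangle$ for almost every $\mu$.

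Split this second moment into a variance and a squared mean. Apply Proposition \ref{p:R} with $k=0$, and use $\langle a|\nabla w_{\mu,\lambda}|^2\rangle\le\Lambda_\mu$. This gives
\[
\frac{{\rm d}\Lambda_\mu}{{\rm d}\mu}\le\Theta\,\mu^{-4/5}\Lambda_\mu+2\,\frac{\Lambda_\mu^2}{\mu^2}.
\]
Dividing by $\Lambda_\mu$ and integrating, we get
\[
0\le\log\frac{\Lambda_\nu}{\Lambda_{\nu'}}\le\Theta\,\nu^{1/5}+2\,\frac{\Lambda_\nu}{\nu'}.
\]
The right-hand side tends to $0$ by \eqref{eq:upper}.
\end{proof}

We may therefore compute $\Lambda$ with a fast clock. During one of its steps, the particle typically sees at most one deep well.

\subsection{The resolvent in a deep well}

Choose positive constants $\sigma$, $\gamma$, $\eta$ in this order. Each is taken small enough in terms of $d,\varrho,\alpha$ and the preceding ones. Put
\[
\nu_0:=e^{-\gamma\beta^2},\qquad r:=2r_{\nu_0}=e^{(\gamma/2+o(1))\beta^2}.
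\]
Let $\mathcal A_x=\mathcal A_x(\eta)$ be the event that
\begin{enumerate}
\item[(a)] all cells within distance $2r$ of $x$ are regular;
\item[(b)] $|y-\kappa|\le\eta$, and $|\tU|\le\eta\beta$ on $B(x,R)$;
\item[(c)] $|\tU|\le\kappa\sigma\beta$ on $B(x,r)$.
\end{enumerate}

\begin{lem}\label{l:typical}
For all $\nu$ and $x$, we have $\E[q(x)w(x);\mathcal A_x^c]\le e^{-(\varphi+c)\beta^2}$.
\end{lem}

\begin{proof}
By Lemma \ref{l:apriori}, we may replace $qw$ by $q\wedge1$. Condition (a) fails with probability at most $e^{-c\beta^4}$. The minimum in \eqref{eq:phi} is attained only at $\kappa$, so the event $|y-\kappa|>\eta$ contributes at most $e^{-(\varphi+c)\beta^2}$.

By the Gaussian bound \eqref{eq:gauss}, the conditions on $\tU$ fail with probability at most
\[
CR^de^{-c_0\eta^2\beta^2}+Cr^de^{-c_0\kappa^2\sigma^2\beta^2},
\]
where $c_0$ depends only on $d$ and $\varrho$. This is at most $e^{-c\beta^2}$, because $\gamma$ is small in terms of $\sigma$. Since $\tU$ is independent of $y$, the claim follows.
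\end{proof}

The \emph{well} at $x$ is the closed ball $\mathcal W:=\{\Gamma(\cdot-x)\ge\sigma\}$. It lies in the interior of the ball $\mathcal W_1:=\{\Gamma(\cdot-x)\ge\sigma/2\}$. On the event $\mathcal A_x$,
\begin{equation}\label{eq:shape}
\begin{aligned}
a&\ge e^{\kappa\sigma\beta^2/3}&&\text{on }\mathcal W_1,\\
a&\ge e^{-\eta\beta^2}&&\text{on }B(x,R),\\
q&\le e^{-\kappa\beta^2/2}&&\text{on }B(x,r)\setminus\mathcal W .
\end{aligned}
\end{equation}
The second bound uses $\Gamma_\beta\ge0$. Define the mass and the capacity of the well by
\[
M:=\int_{\mathcal W}q,\qquad\capa:=\min\Big\{\mathcal E(f)+\nu_0\int mf^2:\ f\in H^1,\ f=1\text{ on }\mathcal W\Big\}.
\]

\begin{lem}\label{l:well}
Uniformly on $\mathcal A_x$,
\[
\capa\ge e^{-2\eta\beta^2},\qquad\frac{q(x)}\Theta\le M\le e^{3\eta\beta^2},\qquad w_{\nu_0,\lambda}(x)=(1+o(1))\,\frac{\capa}{\capa+\lambda M}.
\]
\end{lem}

\begin{proof}
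The bounds on $M$ follow from \eqref{eq:loga} and from (b).

The minimizer for $\capa$ is the function $h(x')$ given by the $P_{x'}$-probability of hitting $\mathcal W$ before the $\nu_0$-clock rings. The distribution $\mathsf e:=\nu_0mh-\nabla\cdot a\nabla h$ is a positive measure on $\mathcal W$, with total mass $\capa$. By \eqref{eq:shape} and the Poincar\'e inequality, and by \eqref{eq:sob},
\[
\int_{B(x,R)}(1-h)^2\le\Theta e^{\eta\beta^2}\capa,\qquad\int_{B(x,R)}mh^2\le\Theta\,\capa .
\]
Since $|\G\cap B(x,R)|\ge1$, we obtain $1\le\Theta e^{\eta\beta^2}\capa$. This is the bound on $\capa$.

Now let $w=w_{\nu_0,\lambda}$. On $\mathcal W_1$ we have $m=0$, so $\mathcal Lw=\lambda w/T$ there. Lemma \ref{l:apriori} and \eqref{eq:shape} give $\int_{\mathcal W_1}|\nabla w|^2\le\Theta e^{-\kappa\sigma\beta^2/3}$. By \eqref{eq:E2},
\begin{equation}\label{eq:osc}
\sup_{\mathcal W}|w-w(x)|\le e^{-\kappa\sigma\beta^2/7}.
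\end{equation}
The function $1-w$ solves $\nu_0m(1-w)-\nabla\cdot a\nabla(1-w)=\lambda qw$. Testing against $h$ gives
\begin{equation}\label{eq:balance}
\int(1-w)\,{\rm d}\mathsf e=\lambda\int_{\mathcal W}qw+\lambda\int_{\mathcal W^c}qwh .
\end{equation}
In the last integral, the part inside $B(x,r)$ is at most $Cr^de^{-\kappa\beta^2/2}$, by \eqref{eq:shape}. The part outside $B(x,r)$ is at most $Cr^de^{C\beta^3-\beta^5}$, by \eqref{eq:loga} and \eqref{eq:K}. So this integral is at most $e^{-\kappa\beta^2/3}$.

Inserting \eqref{eq:osc} in \eqref{eq:balance}, we find
\[
w(x)=\frac{\capa}{\capa+\lambda M}+O\big(e^{-\kappa\sigma\beta^2/7}+e^{-\kappa\beta^2/3}/\capa\big).
\]
The main term is at least $e^{-6\eta\beta^2}$. Since $\eta$ is small in terms of $\sigma$, the relative error tends to $0$.
\end{proof}

\subsection{Scaling condition}

\begin{proof}[Proof of Proposition \ref{p:S}]
\emph{Size of $\Lambda$.} By Lemma \ref{l:well}, we have $w_{\nu_0,\lambda}(x)\ge e^{-7\eta\beta^2}$ on $\mathcal A_x$. Restricting to $y\in[\kappa,\kappa+1/\beta]$ shows that
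\[
\E[q(x);\mathcal A_x]\ge e^{-(\varphi+o(1))\beta^2}.
\]
The quantity $\Lambda_{\nu_0}(\lambda)$ does not depend on $\eta$, which can be taken arbitrarily small. Together with \eqref{eq:upper}, this gives
\begin{equation}\label{eq:size}
\Lambda_{\nu_0}(\lambda)=e^{-(\varphi+o(1))\beta^2}.
\end{equation}
By Lemma \ref{l:clock}, the first assertion follows.

\emph{Deepening the well.} Fix $\lambda>0$, put $l:=\log\lambda$, and fix $x\in Q_0$. Let $\Psi$ be the shift of the noise by $-l\beta^{-1}\varrho_\beta(\cdot-x)$. It sends $y$ to $y+l/\beta^2$ and leaves $\tU$ unchanged. The Cameron--Martin formula reads
\begin{equation}\label{eq:CM}
\E[F]=\E\big[(F\circ\Psi)\,e^{-ly-l^2/2\beta^2}\big].
\end{equation}
Put $\mathcal A^\circ:=\mathcal A_x\cap\Psi^{-1}\mathcal A_x$. Both $\mathcal A^\circ$ and $\Psi\mathcal A^\circ$ contain $\mathcal A_x(\eta/2)$, up to an event of probability $e^{-c\beta^4}$. Here we use \eqref{eq:CM} and the Cauchy--Schwarz inequality to bound the probability that a cell is irregular for the shifted noise. So the bound of Lemma \ref{l:typical} holds for the complements of both events. By \eqref{eq:size}, these complements make a negligible contribution to $\Lambda_{\nu_0}$.

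On $\mathcal A^\circ$, the shift multiplies $a$ by $\exp(l\,\Gamma_\beta(\cdot-x))$. It changes $m$ only on a set of volume at most $CR^d$. We record its effect on three quantities. The constants in $O(\sigma)$ depend only on $l$.
\begin{itemize}
\item The value $q(x)$ is multiplied by $\lambda$.
\item The mass $M$ is multiplied by $\lambda e^{O(\sigma)}$. Indeed, by (b), we have $q\le q(x)e^{-\kappa\sigma\beta^2/2}$ on the part of $\mathcal W$ where $\Gamma_\beta(\cdot-x)\le1-\sigma$. Since $M\ge q(x)/\Theta$, this part is negligible.
\item The capacity is multiplied by $e^{O(\sigma)}$. Indeed, its definition involves $a$ only outside $\mathcal W$, where $0\le\Gamma_\beta(\cdot-x)\le2\sigma$. The change of $m$ adds at most $C\nu_0R^d$. This is $o(\capa)$, because $\eta$ is small in terms of $\gamma$.
\end{itemize}
Apply Lemma \ref{l:well} before and after the shift. On $\mathcal A^\circ$, we obtain
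\[
\big(q(x)\,w_{\nu_0,1}(x)\big)\circ\Psi=e^{O(\sigma)}\,\lambda\,q(x)\,w_{\nu_0,\lambda}(x).
\]
On this event we also have $e^{-ly}=\lambda^{-\kappa}e^{O(\sigma)}$. So \eqref{eq:CM} gives
\[
\E\big[q(x)w_{\nu_0,1}(x);\Psi\mathcal A^\circ\big]=e^{O(\sigma)}\lambda^{-\kappa}\,\E\big[\lambda q(x)w_{\nu_0,\lambda}(x);\mathcal A^\circ\big].
\]
Averaging over $x\in Q_0$ and using \eqref{eq:Lambda}, we get
\[
\Lambda_{\nu_0}(\lambda)=e^{O(\sigma)}\lambda^\kappa\,\Lambda_{\nu_0}(1).
\]
By Lemma \ref{l:clock}, the two rates $\nu_0$ may be replaced by $\nu'$ and $\nu$. The resulting ratio does not depend on $\sigma$, so we can let $\sigma\to0$.
\end{proof}

\subsection{Deep well condition}

\begin{proof}[Proof of Proposition \ref{p:D}]
Choose $\sigma$ so small that $\Gamma(\delta e_1)\le1-4\sigma$. Choose $\gamma$ and $\eta$ as above, with $3\eta\le\delta$. Let $\mathcal D$ be the set of points $x$ for which $\mathcal A_x$ occurs. Then (1) is Lemma \ref{l:typical}, and (3) follows from (b).

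For $x\in\mathcal D$ and $\delta<|x'-x|\le r$, conditions (b) and (c) give
\[
\beta^{-2}\log\frac{a(x')}{a(x)}\le-(\kappa-\eta)\big(4\sigma-o(1)\big)+\kappa\sigma\le-2\kappa\sigma .
\]
By \eqref{eq:E3}, the probability in (2) is at most $\Theta r^de^{-2\kappa\sigma\beta^2}\le e^{-c\beta^2}$.
\end{proof}

\appendix

\section{Truncation and Geometry of the Good Set}\label{appA}

Let $g=f*(\xi\one_A)$, where $A\subset\R^d$ is measurable and $\|f\|_{H^{d+2}}\le1$. The Sobolev embedding and Gaussian concentration give, for every box $\square$,
\begin{equation}\label{eq:gauss}
\mathbb P\big[\|g\|_{C^2(\square)}>s\big]\le Ce^{-cs^2},
\end{equation}
with constants that depend only on $d$. The $H^{d+2}$ norm of $\varrho_\beta$ is bounded. Hence such a bound holds for $U^z$ and $U_\beta$, and therefore also for $\tU$.

\begin{proof}[Proof of Lemma \ref{l:trunc}]
The field $U^z$ vanishes outside $CR^d$ boxes. By \eqref{eq:gauss}, the bound $\|U^z\|_{C^2}\le\beta^2$ fails with probability at most $e^{-c\beta^4}$.

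Call a box \emph{high} if $\sup|U^z|>\sqrt\beta$ on it. A box is high with probability at most $e^{-c\beta}$. Split the boxes into $C\beta^{3d}$ classes, so that these events are independent within each class. If more than $\beta^{3d+4}$ boxes are high, then some class contains at least $c\beta^4$ high boxes. This has probability at most
\[
C\beta^{3d}\big(CR^de^{-c\beta}\big)^{c\beta^4}\le e^{-\beta^4}.
\]
This proves the first claim.

Next, $\|\varrho-\varrho_\beta\|_{H^{d+2}}\le e^{-c\beta^3}$. By a union bound, with probability $1-o(1)$ we have $\hU=U_\beta$ and
\[
|U-\hU|+|\nabla(U-\hU)|\le e^{-\beta^{5/2}}\qquad\text{on }B(0,e^{\beta^{5/2}}).
\]
The drift of $X$ is at most $C\beta^3$, and $T\le e^{C\beta^2}$. This gives (1).

The process $\bm x_\epsilon(\beta t)$ has generator $\Delta-\beta\nabla U\cdot\nabla$. Stop both processes at time $KT$ or when they leave the ball. By Girsanov's theorem, the relative entropy of the two stopped laws is at most $\beta^2e^{-2\beta^{5/2}}KT=o(1)$. Pinsker's inequality and (1) give (2).
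\end{proof}

\begin{proof}[Proof of Lemma \ref{l:good}]
Call a box \emph{bad} if $\sup|\hU|>2^d\sqrt\beta$ on it. A bad box is high for some regular cell. So every cube of side $100R$ contains at most $CR/\beta$ bad boxes.

We group the bad boxes by the rectangle procedure of Aizenman and Lebowitz \cite{AL88}. Every bad box is declared \emph{spanned}. If two spanned rectangles are at $\ell^\infty$-distance at most $2$, then the smallest rectangle containing both is also spanned.

Consider the bad boxes in a spanned rectangle, and project them on any axis. By induction, the projection reaches both ends of the side and has no gap longer than $2$. So the longest side is at most three times the number of these boxes.

Suppose that some spanned rectangle has a side longer than $R/2$. Take a first such rectangle in its construction. Its sides are at most $R+2$, and it contains at least $R/6$ bad boxes. This is impossible. Hence all spanned rectangles have sides at most $CR/\beta$.

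Call the maximal spanned rectangles \emph{holes}, and let $\G$ be the closure of the complement of their union. Distinct holes are at distance at least $3$. The longest sides of the holes that meet a cube of side $10R$ add up to at most $CR/\beta$. This proves (1). It also proves (2), since the holes exclude only $CR/\beta$ values of $\ell$.

For a hole $H$, put $\chi_H:=(1-\operatorname{dist}_\infty(\cdot,H))_+$. Its \emph{collar} is the set $\{0<\chi_H<1\}$. The collars are disjoint and lie in $\G$. Each is, up to its boundary, a connected union of at most $R^d$ boxes. So its Poincar\'e constant is bounded by a power of $\beta$.

Let $f_H$ be the average of $f$ over the collar, and put
\[
\tilde f:=f+\sum_H\chi_H\,(f_H-f).
\]
This function is constant on every hole. The Poincar\'e inequality on the collars gives
\[
\int|\nabla\tilde f|^2+\int m|f-\tilde f|^2\le\Theta\,\mathcal E(f),\qquad\int|\tilde f|\le\Theta\int m|f| .
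\]
The first bound also holds with the left-hand side restricted to a cube and the right-hand side restricted to its $R$-neighborhood.

Now \eqref{eq:poinc} follows from the Poincar\'e inequality for $\tilde f$ on a cube. The inequality \eqref{eq:sob} follows from the H\"older and Sobolev inequalities for $\tilde f$, which is where $d\ge3$ is needed. The inequality \eqref{eq:nash} follows from Nash's inequality
\[
\|\tilde f\|_2^2\le C\,\|\nabla\tilde f\|_2^{2d/(d+2)}\,\|\tilde f\|_1^{4/(d+2)} .
\]
Finally, (3) holds with $\Phi:=\tilde f$ for the identity map $f(x)=x$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL88} M. Aizenman, J. L. Lebowitz: Metastability effects in bootstrap percolation. J. Phys. A \textbf{21}, 3801--3813 (1988)

\bibitem{AK} S. Armstrong, T. Kuusi: Renormalization group and elliptic homogenization in high contrast. arXiv:2405.10732 (2024)

\bibitem{Aro68} D. G. Aronson: Non-negative solutions of linear parabolic equations. Ann. Scuola Norm. Sup. Pisa \textbf{22}, 607--694 (1968)

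\bibitem{BC11} M. T. Barlow, J. \v Cern\'y: Convergence to fractional kinetics for random walks associated with unbounded conductances. Probab. Theory Related Fields \textbf{149}, 639--673 (2011)

\bibitem{Bas93} H. B\"assler: Charge transport in disordered organic photoconductors. Phys. Status Solidi B \textbf{175}, 15--56 (1993)

\bibitem{BL10} J. Beltr\'an, C. Landim: Tunneling and metastability of continuous time Markov chains. J. Stat. Phys. \textbf{140}, 1065--1114 (2010)

\bibitem{BBM05} G. Ben Arous, L. V. Bogachev, S. A. Molchanov: Limit theorems for sums of random exponentials. Probab. Theory Related Fields \textbf{132}, 579--612 (2005)

\bibitem{BAC07} G. Ben Arous, J. \v Cern\'y: Scaling limit for trap models on $\Z^d$. Ann. Probab. \textbf{35}, 2356--2384 (2007)

\bibitem{Ber96} J. Bertoin: \emph{L\'evy Processes}. Cambridge University Press (1996)

\bibitem{Bil99} P. Billingsley: \emph{Convergence of Probability Measures}, second edition. Wiley (1999)

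\bibitem{Bou92} J.-P. Bouchaud: Weak ergodicity breaking and aging in disordered systems. J. Phys. I France \textbf{2}, 1705--1713 (1992)

\bibitem{BEGK} A. Bovier, M. Eckhoff, V. Gayrard, M. Klein: Metastability in reversible diffusion processes I. J. Eur. Math. Soc. \textbf{6}, 399--424 (2004)

\bibitem{CW17} J. \v Cern\'y, T. Wassmer: Aging of the Metropolis dynamics on the random energy model. Probab. Theory Related Fields \textbf{167}, 253--303 (2017)

\bibitem{CD16} A. Chiarini, J.-D. Deuschel: Invariance principle for symmetric diffusions in a degenerate and unbounded stationary and ergodic random medium. Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{52}, 1535--1563 (2016)

\bibitem{CM82} D. Cioranescu, F. Murat: Un terme \'etrange venu d'ailleurs. In: \emph{Nonlinear Partial Differential Equations and Their Applications, Coll\`ege de France Seminar, Vol. II}. Pitman (1982)

\bibitem{CGQ} N. Clozeau, A. Gloria, S. Qi: Quantitative homogenization for log-normal coefficients. Preprint (2024)

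\bibitem{EK86} S. N. Ethier, T. G. Kurtz: \emph{Markov Processes: Characterization and Convergence}. Wiley (1986)

\bibitem{Gay19} V. Gayrard: Aging in Metropolis dynamics of the REM: a proof. Probab. Theory Related Fields \textbf{174}, 501--551 (2019)

\bibitem{GT} D. Gilbarg, N. S. Trudinger: \emph{Elliptic Partial Differential Equations of Second Order}. Springer (2001)

\bibitem{GO11} A. Gloria, F. Otto: An optimal variance estimate in stochastic homogenization of discrete elliptic equations. Ann. Probab. \textbf{39}, 779--856 (2011)

\bibitem{KL26} S. Kim, J. Lee: Metastability of interacting stochastic systems with countably many metastable states: beyond positive recurrence. arXiv:2609.02331 (2026)

\bibitem{LLS24} C. Landim, J. Lee, I. Seo: Metastability and time scales for parabolic equations with drift 1: the first time scale. Arch. Ration. Mech. Anal. \textbf{248}, 78 (2024)

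\bibitem{LLS25} C. Landim, J. Lee, I. Seo: Metastability and time scales for parabolic equations with drift 2: the general time scale. arXiv:2402.07695 (2024)

\bibitem{LMS25} C. Landim, D. Marcondes, I. Seo: A resolvent approach to metastability. J. Eur. Math. Soc. \textbf{27}, 1563--1618 (2025)

\bibitem{Mat94} P. Mathieu: Zero white noise limit through Dirichlet forms, with application to diffusions in a random medium. Probab. Theory Related Fields \textbf{99}, 549--580 (1994)

\bibitem{MB96} C. Monthus, J.-P. Bouchaud: Models of traps and glass phenomenology. J. Phys. A \textbf{29}, 3847--3869 (1996)

\bibitem{Mou11} J.-C. Mourrat: Scaling limit of the random walk among random traps on $\Z^d$. Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{47}, 813--849 (2011)

\bibitem{NS98} A. Naddaf, T. Spencer: Estimates on the variance of some homogenization problems. Preprint (1998)

\bibitem{Zwa88} R. Zwanzig: Diffusion in a rough potential. Proc. Natl. Acad. Sci. USA \textbf{85}, 2029--2030 (1988)

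\end{thebibliography}
\end{document}
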